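\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[text={160mm,254mm},centering]{geometry}
\usepackage{parskip,amsthm,amsmath,amssymb,hyperref}

\renewcommand{\mathbb}{\mathbf}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remarks}
\renewcommand{\section}{\subsection}
\renewcommand{\thesubsection}{\arabic{subsection}}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_{\ell}}
\DeclareMathOperator{\Sw}{Sw}

\title{Betti numbers of affine varieties and sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
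We give a short proof of D.~Zhang's bound \(2(N+1)^{2N+1}(d+1)^{N}\)
for the total \(\ell\)-adic Betti number of an affine variety with
equations of degree at most \(d\) in \(N\) variables.  The proof gives
the smaller bound \((2d+1)^{N}\), or \((3d+1)^{N}\) in characteristic
two.
\end{abstract}

\section{Introduction}

Let \(k\) be an algebraically closed field, \(\ell\) a prime different
from its characteristic, and \(N,d\) positive integers.  For the zero
locus \(V\subset\Aff^{N}_{k}\) of polynomials \(f_{1},\ldots,f_{r}\) of
degree at most \(d\), put
\[
B(V):=\sum_{i}\dim\HH^{i}(V;\mathbb{Q}_{\ell}).
\]
Explicit bounds for \(B(V)\) were found by Milnor \cite{m} when
\(k=\mathbb{C}\), and by Katz \cite{k2} when \(V\) is smooth.  Katz
asked for one that holds without either hypothesis, and Zhang supplied
it.

\begin{theorem*}[Zhang {\cite[Theorem~2]{z}}]
For every such \(V\), one has \(B(V)\leqslant 2(N+1)^{2N+1}(d+1)^{N}\).
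\end{theorem*}

Zhang starts from the Adolphson--Sperber estimate for Euler
characteristics \cite{as}, which comes from Dwork theory.  He treats
hypersurfaces with the weak Lefschetz theorem for perverse sheaves,
extracts a recursion in \(r\) from a Mayer--Vietoris spectral sequence,
and eliminates \(r\) with a theorem of Kronecker.  Later work has
treated compactly supported cohomology \cite{wz} and hypersurfaces in
projective varieties \cite{pzz} by degenerating perverse sheaves, and
sheaves with bounded conductor by ramification theory \cite{ht}.

We replace all four of Zhang's steps by a single argument, which
rests on a computation on the affine line.  Set \(m=2\) if
\(\operatorname{char}k\neq2\), and \(m=3\) if \(\operatorname{char}k=2\).

\begin{theorem}\label{theorem:main}
If \(V\subset\Aff^{N}_{k}\) is the zero locus of any number of
polynomials of degree at most \(d\), then
\[
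B(V)\leqslant(md+1)^{N}.
\]
\end{theorem}

Zhang's theorem follows, because \(md+1\leqslant(N+1)^{2}(d+1)\).

Here is the idea.  In positive characteristic, twisting by a general
Artin--Schreier sheaf \(\cL(th^{e})\) with \(e\geqslant2\) does not
lower the total Betti number.  For compact supports, such a twist can
even take the place of the equation \(h=0\).  This lets us bound
\(B(V)\) by the total Betti number of the exponential sum on \(\Aff^{N}\)
with phase
\[
t_{1}x_{1}^{e}+\cdots+t_{N}x_{N}^{e}+s_{1}f_{1}^{m}+\cdots+s_{r}f_{r}^{m}.
\]
When \(e>md\), the \(f_{j}\) only affect the lower order terms, and that
number is \((e-1)^{N}\).

\begin{remark}
(i) The model for the phase is Milnor's function
\(f_{1}^{2}+\cdots+f_{r}^{2}+\varepsilon^{2}\|x\|^{2}\) for real
varieties \cite{m}.  In positive characteristic one traditionally
encodes the equations by the phase \(\sum y_{j}f_{j}\), in \(r\) more
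variables; see \cite{as,wz}.  General \emph{linear} Artin--Schreier
twists are a familiar tool \cite{kl}, and are used in connection with
Betti bounds in \cite{ss}.  The behaviour of Swan conductors under a
general twist is also standard \cite{gkm}.  What we add is the pair of
inequalities in Proposition~\ref{proposition:twist} and the way they
are combined.

(ii) A general complete intersection has
\(B(V)=\binom{N-1}{r-1}d^{N}+O_{N}(d^{N-1})\); see \cite[\S1.2]{wz}.
Taking \(r\) near \(N/2\) shows that, for \(m=2\), the coefficient
\(2^{N}\) of \(d^{N}\) in Theorem~\ref{theorem:main} is optimal up to a
factor \(O(\sqrt{N})\).
\end{remark}

Zhang also gives bounds involving \(r\), namely \(2r^{r}(rd+3)^{N}\) in
general and \(2^{r}(rd+r+2)^{N}\) for local complete intersections
\cite[Theorems~1 and~3]{z}.  Theorem~\ref{theorem:main} implies both
when \(r\geqslant3\).  For completeness we settle \(r\leqslant2\) in a
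short supplement, on which Theorem~\ref{theorem:main} does not depend.
This gives the following statement, which contains both bounds.

\begin{theorem}\label{theorem:with-r}
If \(V\subset\Aff^{N}_{k}\) is the zero locus of \(r\geqslant1\)
polynomials of degree at most \(d\), then \(B(V)\leqslant2(rd+2)^{N}\).
\end{theorem}

\section{The proofs}

We may assume that \(k=\overline{\mathbb{F}}_{p}\) with \(p\nmid m\ell\).
Indeed, the \(f_{j}\) are defined over a finitely generated subring
\(R\subset k\) containing \(1/m\ell\).  By generic base change
\cite[Th\'eor\`eme~1.9]{fin}, the geometric fibres of the resulting model
of \(V\) have constant Betti numbers over a dense open subset of
\(\operatorname{Spec}R\), and this subset has a point with finite
residue field.

Sheaves are constructible \(\Qlb\)-sheaves.  We write \(B(X,\cF)\) and
\(B_{c}(X,\cF)\) for the total dimensions of \(\HH^{*}(X;\cF)\) and
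\(\HH^{*}_{c}(X;\cF)\).  Fix a nontrivial character of
\(\mathbb{F}_{p}\).  It attaches to each regular function \(h\) a lisse
Artin--Schreier sheaf \(\cL(h)\) of rank one, and
\(\cL(h+h')\simeq\cL(h)\otimes\cL(h')\).  ``Almost all'' means all but
finitely many.

Apart from the usual formalism of \'etale cohomology, we use three
classical facts.

\begin{enumerate}
\item[(A)] \emph{The Grothendieck--Ogg--Shafarevich formula}
\cite[Chapters~1 and~2]{gkm}.  Let \(\cF\) be a sheaf on \(\Aff^{1}\)
with geometric generic stalk \(M\).  Let \(I\) be the inertia group at
\(\infty\), and \(I^{u}\) its ramification subgroups in the upper
numbering.  Then
\[
-\chi(\Aff^{1};\cF)=-\chi_{c}(\Aff^{1};\cF)=\Sw_{\infty}M-\dim M+\delta(\cF),
\]
where
\[
\Sw_{\infty}M=\int_{0}^{\infty}\operatorname{codim}M^{I^{u}}\,du,
\qquad
\delta(\cF)=\sum_{x\in k}(\dim M-\dim\cF_{x}+\Sw_{x}M).
\]
For \(t\neq0\) and \(p\nmid e\), the sheaf \(\cL(tx^{e})\) has Swan
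conductor \(e\) at \(\infty\).  Thus \(I^{u}\) acts nontrivially on it
exactly when \(u\leqslant e\).

\item[(B)] \emph{The two Fourier transforms agree}
\cite[Th\'eor\`eme~1.3.1.1]{l}.  For a sheaf \(\cF\) on \(\Aff^{N}\),
and with coordinates \((x,t)\) on \(\Aff^{N}\times\Aff^{N}\),
\[
R\mathrm{pr}_{2!}\bigl(\mathrm{pr}_{1}^{*}\cF\otimes\cL(t\cdot x)\bigr)
\simeq
R\mathrm{pr}_{2*}\bigl(\mathrm{pr}_{1}^{*}\cF\otimes\cL(t\cdot x)\bigr).
\]
By generic base change, it follows that
\(\HH^{i}_{c}(\Aff^{N};\cF\otimes\cL(t\cdot x))\simeq
\HH^{i}(\Aff^{N};\cF\otimes\cL(t\cdot x))\) for all \(i\), whenever
\(t\) lies in a suitable dense open subset of \(k^{N}\).

\item[(C)] \emph{Nonsingular exponential sums} \cite[Lemme~8.5]{w1}.
If \(P\in k[x_{1},\ldots,x_{N}]\) has degree \(e\) prime to \(p\), and
its leading form defines a smooth hypersurface in \(\mathbb{P}^{N-1}\),
then \(B_{c}(\Aff^{N},\cL(P))=(e-1)^{N}\).
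\end{enumerate}

\subsubsection*{Two inequalities for a general twist}

\begin{lemma}
Let \(\cF\) be a sheaf on \(\Aff^{1}\), and let \(e\geqslant2\) be prime
to \(p\).  For almost all \(t\in k\), the sheaf
\(\cG=\cF\otimes\cL(tx^{e})\) satisfies
\[
B(\Aff^{1},\cF)\leqslant B(\Aff^{1},\cG),\qquad
\dim\cF_{0}\leqslant B_{c}(\Aff^{1},\cG),\qquad
\HH^{2}_{c}(\Aff^{1};\cG)=0.
\]
\end{lemma}

\begin{proof}
The sections of \(\cF\) with finite support form a punctual subsheaf.
Dividing by it lowers the three Betti sums by the same integer, lowers
\(\dim\cF_{0}\) by at most that integer, and does not change
\(\HH^{2}_{c}\).  So we may assume that this subsheaf is zero.  In the
notation of (A), every stalk of \(\cF\) then embeds in \(M\).  Hence
\(\delta(\cF)\geqslant0\) and \(\HH^{0}(\Aff^{1};\cF)\subset M^{I}\).

The pro-\(p\) group \(I^{e}\) acts on \(M\) through a finite quotient.
It acts on \(\cL(tx^{e})\) by a character \(\theta_{t}\), and these
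characters are distinct because
\(\theta_{t}/\theta_{t'}=\theta_{t-t'}\neq1\) for \(t\neq t'\).  Discard
the finitely many \(t\) for which \(\theta_{t}^{-1}\) occurs in \(M\).
The generic stalk \(M'\) of \(\cG\) then has no nonzero invariants or
coinvariants under \(I^{e}\).  In particular
\(\HH^{2}_{c}(\Aff^{1};\cG)=0\).  Moreover \((M')^{I^{u}}\) is zero for
\(u\leqslant e\), and is isomorphic to \(M^{I^{u}}\) for \(u>e\).
Therefore
\[
\Sw_{\infty}M'\geqslant e\dim M,\qquad
\Sw_{\infty}M'-\Sw_{\infty}M=\int_{0}^{e}\dim M^{I^{u}}\,du\geqslant e\dim M^{I}.
\]
Since \(\delta(\cG)=\delta(\cF)\), formula (A) gives
\begin{align*}
B(\Aff^{1},\cG)&\geqslant-\chi(\Aff^{1};\cG)
 \geqslant-\chi(\Aff^{1};\cF)+2\dim\HH^{0}(\Aff^{1};\cF)=B(\Aff^{1},\cF),\\
B_{c}(\Aff^{1},\cG)&\geqslant-\chi_{c}(\Aff^{1};\cG)
 \geqslant(e-1)\dim M\geqslant\dim\cF_{0}.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{proposition:twist}
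Let \(X\) be a separated \(k\)-scheme of finite type, \(\cK\) a sheaf on
\(X\), and \(h\colon X\to\Aff^{1}\) a function.  Let \(e\geqslant2\) be
prime to \(p\).  Then, for almost all \(t\in k\),
\begin{align}
B(X,\cK)&\leqslant B(X,\cK\otimes\cL(th^{e})),\label{eq:ordinary}\\
B_{c}(h^{-1}(0),\cK)&\leqslant B_{c}(X,\cK\otimes\cL(th^{e})).\label{eq:compact}
\end{align}
\end{proposition}

\begin{proof}
Apply the lemma to the finitely many nonzero sheaves \(R^{q}h_{*}\cK\)
and \(R^{q}h_{!}\cK\).  Twisting by the lisse sheaf \(\cL(tx^{e})\)
commutes with \(R^{q}h_{*}\) and \(R^{q}h_{!}\).  The Leray spectral
sequences of \(h\) for the three Betti sums on \(X\) have only the columns
\(0\) and \(1\), because \(\Aff^{1}\) is an affine curve and the twisted
\(\HH^{2}_{c}\) vanish.  So they degenerate.  Finally,
\((R^{q}h_{!}\cK)_{0}=\HH^{q}_{c}(h^{-1}(0);\cK)\) by proper base change.
Summing the inequalities of the lemma over \(q\) gives
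\eqref{eq:ordinary} and \eqref{eq:compact}.
\end{proof}

\subsubsection*{The bound for an arbitrary variety}

\begin{proposition}\label{proposition:diagonal}
Let \(V\subset\Aff^{N}\) be closed, and let \(e\geqslant2\) be prime to
\(p\).  There is a form \(g=t_{1}x_{1}^{e}+\cdots+t_{N}x_{N}^{e}\), with
all \(t_{i}\neq0\), such that
\[
B(V)\leqslant B(V,\cL(g))
\quad\text{and}\quad
\HH^{i}(V;\cL(g))\simeq\HH^{i}_{c}(V;\cL(g))\ \text{ for all } i.
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:ordinary} on \(V\) with \(h=x_{1},\ldots,x_{N}\) in turn.
Each \(t_{i}\) has to avoid a finite set, which depends on
\(t_{1},\ldots,t_{i-1}\).  So the inequality holds for a Zariski dense
set of \(t\in k^{N}\).  Next, the map \(\varphi\colon V\to\Aff^{N}\),
\(x\mapsto(x_{1}^{e},\ldots,x_{N}^{e})\), is finite, and
\(\varphi_{*}\cL(g)=\varphi_{*}\Qlb\otimes\cL(t\cdot x)\).  By (B), the
isomorphisms hold on a dense open set of \(t\).  These two sets meet in
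\((k^{\times})^{N}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Choose \(e\in\{md+1,md+2\}\) prime to \(p\), and take \(g\) as in
Proposition~\ref{proposition:diagonal}.  Put
\(V_{j}=\{f_{1}=\cdots=f_{j}=0\}\), so that \(V_{r}=V\) and
\(V_{0}=\Aff^{N}\).  Remove the equations one at a time, using
\eqref{eq:compact} with \(X=V_{j-1}\), \(h=f_{j}\) and exponent \(m\).
For suitable \(s_{r},\ldots,s_{1}\in k\) we obtain
\begin{align*}
B(V)\leqslant B_{c}(V_{r},\cL(g))
&\leqslant B_{c}\bigl(V_{r-1},\cL(g+s_{r}f_{r}^{m})\bigr)\\
&\leqslant\cdots\leqslant
B_{c}\bigl(\Aff^{N},\cL(g+s_{r}f_{r}^{m}+\cdots+s_{1}f_{1}^{m})\bigr).
\end{align*}
As \(e>md\), the last polynomial has leading form \(g\), which defines a
smooth hypersurface.  By (C), the last term equals
\((e-1)^{N}\leqslant(md+1)^{N}\).
\end{proof}

\subsubsection*{Supplement: one or two equations}

For a hypersurface it is more economical to deform the equation than to
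raise it to a power.  We do so by the degeneration argument of Katz
\cite{k3} and Wan--Zhang \cite[Lemma~3.1]{wz}, written out below.  In
place of (C) we use the following case of
\cite[Th\'eor\`eme~5.1.1]{k1}.

\begin{enumerate}
\item[(C\('\))] Let \(N\geqslant2\), and let \(g\) be a form of degree
\(m\) prime to \(p\) that defines a smooth hypersurface in
\(\mathbb{P}^{N-1}\).  For a general hypersurface \(Y\subset\Aff^{N}\) of
degree \(d\), the cohomology \(\HH^{*}_{c}(Y;\cL(g))\) is concentrated in
degree \(N-1\).  Its Euler characteristic is
\(\int_{\overline{Y}}c(\overline{Y})/((1+H)(1+mH))\), where \(H\) is the
hyperplane class on the projective closure \(\overline{Y}\).
\end{enumerate}

This integral is the coefficient of \(H^{N-1}\) in
\(d(1+H)^{N}/((1+dH)(1+mH))\).  Computing it as a residue in the variable
\(H/(1+H)\), and recalling that \(m\leqslant3\), we find
\begin{equation}\label{eq:general}
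\dim\HH^{N-1}_{c}(Y;\cL(g))=d\sum_{a+b=N-1}(d-1)^{a}(m-1)^{b}\leqslant(d+1)^{N}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem:with-r}]
Suppose first that \(V=\{f=0\}\).  We show that
\(B(V)\leqslant(d+1)^{N}\).  This is clear if \(N=1\) or if \(f\) is
constant, so we exclude these cases.

If \(Z\subset\Aff^{n}\) is the zero locus of one polynomial and \(\cK\)
is lisse on \(\Aff^{n}\), then
\begin{equation}\label{eq:vanishing}
\HH^{i}_{c}(Z;\cK)=0\qquad(i<n-1).
\end{equation}
Indeed, \(\Aff^{n}\) and \(\Aff^{n}\setminus Z\) are smooth and affine,
so by Artin vanishing and duality their \(\HH^{i}_{c}\) vanish for
\(i<n\).  Now take \(g\) as in Proposition~\ref{proposition:diagonal},
with \(e=m\).  The groups \(\HH^{i}(V;\cL(g))\simeq\HH^{i}_{c}(V;\cL(g))\)
vanish for \(i>N-1\) by Artin's theorem, and for \(i<N-1\) by
\eqref{eq:vanishing}.  Thus \(B(V)\leqslant\dim\HH^{N-1}_{c}(V;\cL(g))\).

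Let \(f'\) be a general polynomial of degree \(d\), let
\(W=\{(1-y)f+yf'=0\}\subset\Aff^{N+1}\), and let
\(\pi\colon W\to\Aff^{1}\) be the coordinate \(y\).  Put
\(\cF=R^{N-1}\pi_{!}\cL(g)\).  Applying \eqref{eq:vanishing} to the
fibres gives \(R^{q}\pi_{!}\cL(g)=0\) for \(q<N-1\).  Applying it to
\(W\) then gives
\[
\HH^{0}_{c}(\Aff^{1};\cF)=\HH^{N-1}_{c}(W;\cL(g))=0.
\]
So \(\cF\) has no nonzero section with finite support, and its stalk
\(\cF_{0}=\HH^{N-1}_{c}(V;\cL(g))\) embeds in the generic stalk.  The
latter has dimension at most \((d+1)^{N}\) by \eqref{eq:general}.  This
settles \(r=1\).

For \(r=2\), the Mayer--Vietoris sequence gives
\begin{align*}
B(V)&\leqslant B(\{f_{1}=0\})+B(\{f_{2}=0\})+B(\{f_{1}f_{2}=0\})\\
&\leqslant2(d+1)^{N}+(2d+1)^{N}\leqslant2(2d+2)^{N}.
\end{align*}
For \(r\geqslant3\), use Theorem~\ref{theorem:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as} A.~Adolphson and S.~Sperber, \emph{On the degree of the
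\(L\)-function associated with an exponential sum}, Compositio Math.
\textbf{68} (1988), 125--159.

\bibitem{w1} P.~Deligne, \emph{La conjecture de Weil.~I}, Publ. Math.
IH\'ES \textbf{43} (1974), 273--307.

\bibitem{fin} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie
\(\ell\)-adique}, in SGA~\(4\frac12\), Lecture Notes in Math.
\textbf{569}, Springer, 1977.

\bibitem{ht} H.~Hu and J.-B.~Teyssier, \emph{Estimates for Betti numbers
and relative Hermite--Minkowski theorem for perverse sheaves},
arXiv:2502.11060.

\bibitem{k1} N.~M.~Katz, \emph{Sommes exponentielles}, Ast\'erisque
\textbf{79}, 1980.

\bibitem{gkm} N.~M.~Katz, \emph{Gauss sums, Kloosterman sums, and
monodromy groups}, Ann. of Math. Studies \textbf{116}, Princeton, 1988.

\bibitem{k2} N.~M.~Katz, \emph{Sums of Betti numbers in arbitrary
characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{k3} N.~M.~Katz, \emph{A semicontinuity result for monodromy
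under degeneration}, Forum Math. \textbf{15} (2003), 191--200.

\bibitem{kl} N.~M.~Katz and G.~Laumon, \emph{Transformation de Fourier
et majoration de sommes exponentielles}, Publ. Math. IH\'ES \textbf{62}
(1985), 145--202.

\bibitem{l} G.~Laumon, \emph{Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES
\textbf{65} (1987), 131--210.

\bibitem{m} J.~Milnor, \emph{On the Betti numbers of real varieties},
Proc. Amer. Math. Soc. \textbf{15} (1964), 275--280.

\bibitem{pzz} X.~Pan, D.~Zhang and X.~Zhang, \emph{Asymptotic Betti
bounds for hypersurfaces in a singular variety}, arXiv:2601.20179.

\bibitem{ss} W.~Sawin and M.~Shusterman, \emph{M\"obius cancellation on
polynomial sequences and the quadratic Bateman--Horn conjecture over
function fields}, arXiv:2008.09905.

\bibitem{wz} D.~Wan and D.~Zhang, \emph{Betti number bounds for
varieties and exponential sums}, arXiv:2501.12623.

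\bibitem{z} D.~Zhang, \emph{On sums of Betti numbers of affine
varieties}, arXiv:2411.02970.

\end{thebibliography}
\end{document}
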